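\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{examp}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dist}{\mathrm{dist}}

\title[Normal curvature, a sharp sphere theorem and conjectures of Leung]
{\textbf{Normal curvature, a sharp sphere theorem and conjectures of Leung}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed connected manifold of dimension $n\geq 3$, immersed in a Euclidean unit ball with normal curvature less than $\sqrt{3/2}$, is embedded and is homeomorphic to $S^n$, $\mathbb{C}P^2$, $\mathbb{H}P^2$ or $\mathbb{O}P^2$. The constant is optimal in every dimension. The topology had been determined below $\sqrt{4/3}$ by Petrunin, and below $\sqrt{3/2}$ for $n=3$ by Chow and Wan.

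As an application, we find the optimal dimension-free replacement for two conjectures of Leung, which were disproved by Qian and Tang: a closed odd-dimensional submanifold of a unit sphere with $|B(v,v)|^2<1/2$ for all unit tangent vectors $v$ is homeomorphic to a sphere. The number $1/2$ cannot be increased, even for simply connected minimal submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $W^n$ be a closed connected manifold smoothly immersed in the unit sphere $S^{n+p}(1)$, with second fundamental form $B$, and put
$$\sigma(W)=\max\{\,|B(v,v)|^2~|~v\in TW,\ |v|=1\}.$$
H. Gauchman \cite{Ga86} proved that a minimal $W$ is totally geodesic if $\sigma(W)<1/3$, and for odd $n$ already if $\sigma(W)\leq \frac{n}{3n-2}$. The value $1/3$ is attained by the Veronese embeddings of the four projective planes, all of which have even dimension. In 1991, P. F. Leung \cite{Le91} predicted that in odd dimensions a much weaker bound determines the topology.

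\begin{conj}\label{weak}
A closed minimal submanifold $W^n$ of a unit sphere with $n$ odd and $\sigma(W)\leq\frac{n}{n-1}$ is homeomorphic to $S^n$.
\end{conj}

\begin{conj}\label{strong}
The same conclusion holds under the bound $\sigma(W)<\frac{n+1}{n-1}$.
\end{conj}

T. Hasanis and T. Vlachos \cite{HV01} confirmed both statements for flat normal connections. In general they are false: C. Qian and Z. Z. Tang \cite{QT16} showed that the focal submanifolds of isoparametric hypersurfaces with four distinct principal curvatures satisfy $\sigma=1$ and are not homeomorphic to spheres. This leaves the question of which bound on $\sigma$ does force an odd-dimensional submanifold to be a sphere.

The question belongs to a wider problem raised by M. Gromov \cite{Gr22}. For a smooth immersion $f:W\to\R^N$ with second fundamental form $h$, the (maximal) \emph{normal curvature} is
$$\kappa(f)=\max\{\,|h(v,v)|~|~v\in TW,\ |v|=1\}.$$
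One asks for the infimum $\mathcal{C}(W)$ of $\kappa(f)$ over all $N$ and all immersions of $W$ into the closed unit ball $\mathbb{B}^N$. If the image lies in the unit sphere, then
\begin{equation}\label{kappasigma}
\kappa(f)^2=1+\sigma(W).
\end{equation}
A. Petrunin computed $\mathcal{C}$ for tori in \cite{Pe24a}, and proved in \cite{Pe24b} that a closed submanifold of $\mathbb{B}^N$ with $\kappa(f)<\sqrt{4/3}$ is homeomorphic to a sphere, the Veronese planes being the borderline cases.

Recently, O. Chodosh and C. Li \cite{CL26} strengthened Petrunin's conclusion to a diffeomorphism. They also showed that $\kappa(f)<\sqrt{3/2}$ yields a metric of positive sectional curvature, and that $\mathcal{C}(S^{n-1}\times S^1)=\sqrt{3/2}$. Then T.-K. A. Chow and J. Wan \cite{CW26} used systolic inequalities and Ricci flow with surgery to classify the orientable three-manifolds with $\kappa(f)\leq\sqrt{3/2}$. In particular, only $S^3$ occurs when the inequality is strict.

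Our main result determines the topology below $\sqrt{3/2}$ in all dimensions.

\begin{thm}\label{main}
Let $W$ be a closed connected manifold of dimension $n\geq 3$, and let $f:W\to\mathbb{B}^N$ be a smooth immersion with $\kappa(f)<\sqrt{3/2}$. Then $f$ is an embedding, and one of the following holds.

(1). $W$ is homeomorphic to $S^n$.

(2). $n=4$ and $W$ is homeomorphic to $\mathbb{C}P^2$.

(3). $n=8$ or $16$, and $W$ is diffeomorphic to $\mathbb{H}P^2$ or $\mathbb{O}P^2$, respectively.
\end{thm}

The round sphere and the Veronese planes show that all three cases occur. Returning to unit spheres, we obtain the following substitute for Conjectures \ref{weak} and \ref{strong}.

\begin{thm}\label{leung}
Let $W^n$ be a closed connected manifold immersed in $S^{n+p}(1)$, not necessarily minimally, with $n\geq 3$.

(1). If $\sigma(W)<1/2$ and $n$ is odd, or more generally $n\neq 4,8,16$, then $W$ is homeomorphic to $S^n$.

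(2). For every $n\geq 3$ there is such a $W^n$ with $\sigma(W)=1/2$ which is homeomorphic neither to a sphere nor to a projective plane. For $n=3$ it can be chosen minimal, and for $n=5$ minimal and simply connected.
\end{thm}

Thus $1/2$ is the largest constant $c$ such that every closed odd-dimensional minimal submanifold with $\sigma<c$ is a topological sphere. Concerning Gromov's problem, we get

\begin{cor}\label{gromov}
If a closed connected manifold $W$ of dimension at least $3$ is homeomorphic neither to a sphere nor to a projective plane, then $\mathcal{C}(W)\geq\sqrt{3/2}$. Moreover, $\mathcal{C}(\mathrm{SU}(3)/\mathrm{SO}(3))=\sqrt{3/2}$.
\end{cor}

\begin{rem}
1). For $n=3$, the topological conclusion of Theorem \ref{main} is that of \cite{CW26}. The proof below is different, and it obtains simple connectivity without any curvature flow.

2). We do not determine the smooth structure in cases (1) and (2) of Theorem \ref{main}, and we do not classify the immersions with $\kappa(f)=\sqrt{3/2}$. For \emph{minimal} submanifolds of one fixed odd dimension $n\geq7$, we only show that the best constant lies in $[\frac12,\frac{n-1}{n+1}]$.
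\end{rem}

The starting point of the proof is taken from \cite{Pe24b}: one estimates the chord of a geodesic by the bow lemma and cuts $W$ along the perpendicular bisector of this chord. Below $\sqrt{4/3}$, no point of the ball is far from both ends of the chord, and the bisector splits $W$ into two discs. Below $\sqrt{3/2}$ such points may exist. We observe that they lie in a region where a squared distance function is strictly convex on $W$, so that removing them amounts, up to homotopy, to removing a set of codimension $n$. We then let the geodesic vary over the whole unit tangent bundle. Reversing the geodesic exchanges the two sides of the bisector, and arguments of Borsuk--Ulam type turn this symmetry into restrictions on the fundamental group and the cohomology.

Section 2 contains the construction of the set to be removed. In Section 3 we study the two sides of the bisector and show that $W$ is simply connected and embedded. Theorem \ref{main} is proved in Section 4. The examples needed for Theorem \ref{leung} and Corollary \ref{gromov} are given in Section 5.

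\section{Constructions on the unit tangent bundle}

This section collects the metric estimates on which the topological arguments rest. Throughout Sections 2--4, $f:W^n\to\mathbb{B}^N$ is as in Theorem \ref{main} and $W$ carries the induced metric. Fix a number $\kappa\geq\kappa(f)$ with
\begin{equation}\label{choice}
\frac23<\frac1{\kappa^2}<\frac7{10},\qquad\text{and put}\quad r=\frac{\pi}{\kappa}.
\end{equation}
Part (1) of the first lemma is a special case of Schur's bow lemma (cf. \cite{Pe24b}).

\begin{lem}\label{bow}
Let $\gamma:\R\to W$ be a unit speed geodesic and $c=f\circ\gamma$. Then

(1). $|c(L)-c(0)|\geq\frac{2}{\kappa}\sin\frac{\kappa L}{2}$ for $0\leq L\leq 2r$. In particular, $|c(r)-c(0)|\geq 2/\kappa$, and $c(L)\neq c(0)$ for $0<L<2r$.

(2). $\left|\frac12\big(c(\frac r2)+c(-\frac r2)\big)-c(0)\right|\leq 1/\kappa$.

(3). $|c(0)|^2>2/5$.
\end{lem}

\begin{proof}
Since $|c''|\leq\kappa$, the angle between $c'(s)$ and $c'(t)$ is at most $\kappa|s-t|$. As $\kappa L/2\leq\pi$, this gives
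$$\langle c(L)-c(0),c'(L/2)\rangle\geq\int_{-L/2}^{L/2}\cos\kappa t\,dt=\frac2\kappa\sin\frac{\kappa L}{2},$$
which proves (1). The vector in (2) equals $\frac12\int_0^{r/2}(c'(t)-c'(-t))\,dt$, so its length is at most $\int_0^{r/2}\sin\kappa t\,dt=1/\kappa$. Finally, (1) and $|c(r)|\leq1$ give $|c(0)|\geq 2/\kappa-1>\sqrt{8/3}-1$, and $(\sqrt{8/3}-1)^2=0.4006\ldots>2/5$.
\end{proof}

Let $m:E\to W$ be the unit tangent bundle. For $\xi\in E$, let $\gamma_\xi$ be the geodesic with initial vector $\xi$, and set
$$x_\pm(\xi)=\gamma_\xi(\pm r/2),\qquad b(\xi)=\tfrac12\big(f(x_+(\xi))+f(x_-(\xi))\big).$$
Replacing $\xi$ by $-\xi$ exchanges $x_+$ and $x_-$ and leaves $b$ unchanged. By Lemma \ref{bow} (1) and the parallelogram law,
\begin{equation}\label{b}
|b|^2\leq 1-\kappa^{-2}<1/3.
\end{equation}
We shall work on the closed $(3n-1)$-manifold
$$X=E\times W,\qquad\text{with the free involution}\quad\iota(\xi,z)=(-\xi,z).$$
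The letters $m$, $x_\pm$ and $z$ will also denote the evident maps $X\to W$. Define $\varphi:X\to[0,\infty]$ by
\begin{equation}\label{phi}
\varphi(\xi,z)=\Big|f(z)+\frac{b}{3|b|^2}\Big|^2=|f(z)|^2+\frac{6\langle f(z),b\rangle+1}{9|b|^2},\qquad b=b(\xi),
\end{equation}
with $\varphi=\infty$ where $b=0$. This function is continuous and $\iota$-invariant, and it is smooth where it is finite.

\begin{lem}\label{cap}
(1). If $|f(z)-f(x_+(\xi))|\geq 2/\kappa$ and $|f(z)-f(x_-(\xi))|\geq 2/\kappa$, then $\varphi(\xi,z)<2/3$.

(2). $\varphi(\xi,m(\xi))>\kappa^{-2}$ for every $\xi\in E$.

(3). If $\varphi(\xi,z)<\kappa^{-2}$, the Hessian of $\varphi(\xi,\cdot):W\to\R$ at $z$ is positive definite.
\end{lem}

\begin{proof}
(1). Adding the squares of the two inequalities, we get $8\kappa^{-2}\leq 4-4\langle f(z),b\rangle$. Hence $\langle f(z),b\rangle<-1/3$ by \eqref{choice}. In particular $b\neq0$, and \eqref{b} and \eqref{phi} give $\varphi<1-\frac{1}{9|b|^2}<\frac23$.

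(2). We may assume $b\neq0$. By Lemma \ref{bow} (2), (3) and \eqref{choice},
$$2\langle f(m),b\rangle=|f(m)|^2+|b|^2-|f(m)-b|^2>|b|^2-\tfrac3{10}.$$
Thus $6\langle f(m),b\rangle+1>3|b|^2$, and $\varphi(\xi,m)>\frac25+\frac13>\frac7{10}>\kappa^{-2}$.

(3). On a unit vector $v\in T_zW$, the Hessian takes the value
$$2+2\Big\langle h(v,v),f(z)+\frac{b}{3|b|^2}\Big\rangle\geq 2-2\kappa\sqrt{\varphi}>0.\qedhere$$
\end{proof}

Write $\nabla_z\varphi$ for the gradient in the second variable, and let
$$\Gamma^{+}=\{(\xi,z)\in X~|~\varphi<\kappa^{-2},\ \nabla_z\varphi=0\}.$$
By Lemma \ref{cap} (3) and the implicit function theorem, $\Gamma^+$ is a submanifold of codimension $n$ and the projection $\Gamma^+\to E$ is a local diffeomorphism. Consequently the normal bundle of $\Gamma^+$ is isomorphic to $z^*TW$. By Sard's theorem we can choose a regular value $\rho\in(\frac23,\kappa^{-2})$ of $\varphi|_{\Gamma^+}$. It is here that the strict inequality $\kappa^2<3/2$ is essential. Put
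$$\Gamma=\Gamma^+\cap\{\varphi\leq\rho\},\qquad Y=\{\varphi>\rho\}\subset X.$$
Then $Y$ is open, and $\Gamma$ is a compact $(2n-1)$-manifold with boundary, possibly empty or disconnected. Both are $\iota$-invariant. We denote the quotients of $X,Y,\Gamma$ by $X',Y',\Gamma'$. Thus $X'=E'\times W$, where $E'=E/\{\pm1\}$ is the projectivized tangent bundle.

\begin{prop}\label{codim}
The inclusions $Y\subset X\setminus\Gamma$ and $Y'\subset X'\setminus\Gamma'$ are weak homotopy equivalences, and the pairs $(X,Y)$ and $(X',Y')$ are $(n-1)$-connected. In particular, with any coefficients, the restrictions $H^k(X)\to H^k(Y)$ and $H^k(X')\to H^k(Y')$ are injective for $k\leq n-1$ and bijective for $k\leq n-2$.
\end{prop}

\begin{proof}
Choose a smooth function $\chi\geq0$ equal to $1$ on $[0,\rho]$ and to $0$ on $[\kappa^{-2},\infty]$. Consider the flow of the smooth vector field $\chi(\varphi)(0,\nabla_z\varphi)$ on $X$. It fixes $\Gamma$ pointwise and does not decrease $\varphi$, so in positive time it maps each of $X\setminus\Gamma$ and $Y$ into itself.

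At a point outside $Y\cup\Gamma$ we have $\nabla_z\varphi\neq0$. As long as the trajectory of this point stays in $\{\varphi\leq\rho\}$, the quantity $\frac{d}{dt}\varphi=|\nabla_z\varphi|^2$ is nondecreasing by Lemma \ref{cap} (3). Hence the trajectory enters $Y$ in finite time. Since $Y$ is open and forward invariant, each compact subset of $X\setminus\Gamma$ is carried into $Y$ in finite time. Therefore $Y\subset X\setminus\Gamma$ is a weak homotopy equivalence.

As $\Gamma$ has codimension $n$, the pair $(X,X\setminus\Gamma)$ is $(n-1)$-connected by general position. The flow commutes with $\iota$, so the same arguments apply to the quotients.
\end{proof}

We shall also need the first degree in which the relative cohomology can be nonzero. If $E$ and $W$ are orientable, Proposition \ref{codim} and Poincar\'e--Lefschetz duality give an isomorphism
\begin{equation}\label{duality}
H^n(X,Y;\Lambda)\cong H^n(X,X\setminus\Gamma;\Lambda)\cong H_{2n-1}(\Gamma;\Lambda),
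\end{equation}
natural in the coefficient ring $\Lambda$. In this case $\Gamma$ is orientable, being immersed in $E$ with codimension zero. So the last group is the free $\Lambda$-module on the fundamental classes of the components of $\Gamma$ without boundary. With $\Z_2$ coefficients, the same description holds for $(X',Y')$ and $\Gamma'$.

\section{Bisectors and the fundamental group}

Our next task is to divide $Y$ into two sides which are exchanged by $\iota$. Points that are close in $\R^N$ need not be close in $W$, so we cut only along that part of the bisector which is intrinsically close to $x_+$ and $x_-$.

We begin on the universal cover $\widetilde W$, which is complete but is not yet known to be compact. Let $\widetilde E$ be its unit tangent bundle and $\widetilde X=\widetilde E\times\widetilde W$. Define $m$, $x_\pm$ and $\iota$ as before, and keep the letters $f$ and $\varphi$ for the pull-backs of these maps. Let $\widetilde Y=\{\varphi>\rho\}$ be the preimage of $Y$ under the covering $\widetilde X\to X$, and put
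$$O=\{(\xi,z)\in\widetilde Y~|~\dist(z,x_+(\xi))<r,\ \dist(z,x_-(\xi))<r\},$$
where $\dist$ is the Riemannian distance in $\widetilde W$.

\begin{lem}\label{sides}
There are open sets $Y_+,Y_-\subset\widetilde Y$ such that
$$Y_+\cup Y_-=\widetilde Y,\qquad Y_+\cap Y_-=O,\qquad \iota(Y_+)=Y_-.$$
\end{lem}

\begin{proof}
Since $n\geq3$, the manifold $\widetilde X$ is simply connected, and the pair $(\widetilde X,\widetilde Y)$ is $2$-connected by Proposition \ref{codim}. Hence $\widetilde Y$ is connected and simply connected.

Let $Z\subset\widetilde Y$ be the zero set of the function
$$\ell(\xi,z)=|f(z)-f(x_-(\xi))|^2-|f(z)-f(x_+(\xi))|^2,$$
which satisfies $\ell\circ\iota=-\ell$. On $Z$ the two Euclidean distances are equal, and they are less than $2/\kappa$ by Lemma \ref{cap} (1), because $\varphi>2/3$ on $\widetilde Y$. By Lemma \ref{bow} (1), neither $\dist(z,x_+)$ nor $\dist(z,x_-)$ takes the value $r$ on $Z$. It follows that $Z_0=Z\cap O$ and $Z_1=Z\setminus O$ are both closed in $\widetilde Y$. The sets $U_i=\widetilde Y\setminus Z_i$, $i=0,1$, are thus open and $\iota$-invariant. They cover $\widetilde Y$, and $\ell\neq0$ on $U_0\cap U_1$.

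Gluing $U_0\times\{\pm1\}$ to $U_1\times\{\pm1\}$ by the transition function $\mathrm{sign}\,\ell$, we obtain a double cover of $\widetilde Y$. It must be trivial. So there are locally constant functions $s_i:U_i\to\{\pm1\}$ with $s_0s_1=\mathrm{sign}\,\ell$ on $U_0\cap U_1$. As $\ell$ is odd, the functions
$$s_0\cdot(s_0\circ\iota)\ \text{ on }U_0,\qquad -s_1\cdot(s_1\circ\iota)\ \text{ on }U_1$$
agree on the overlap. They therefore define a constant $\epsilon\in\{\pm1\}$ on $\widetilde Y$.

To find $\epsilon$, fix $y\in\widetilde W$ and consider the sphere $\{(\xi,y)~|~m(\xi)=y\}$. It lies in $\widetilde Y$ by Lemma \ref{cap} (2). Since $\dist(y,x_\pm(\xi))\leq r/2$, it lies in $O\subset U_1$. The sphere is connected and $\iota$-invariant, so $s_1\circ\iota=s_1$ on it. Hence $\epsilon=-1$, that is, $s_0\circ\iota=-s_0$. The sets $Y_\pm=s_0^{-1}(\pm1)\cup O$ have the required properties.
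\end{proof}

\begin{prop}\label{embedded}
$W$ is simply connected and $f$ is an embedding.
\end{prop}

\begin{proof}
It suffices to show that $f$ is injective on $\widetilde W$. Suppose that $f(y)=f(z)$ for distinct points $y,z\in\widetilde W$. Then $\dist(y,z)\geq 2r$ by Lemma \ref{bow} (1). Consider the sphere $S=\{(\xi,z)~|~m(\xi)=y\}$. On $S$ we have $\varphi(\xi,z)=\varphi(\xi,y)>\rho$ and $\dist(z,x_\pm(\xi))\geq 3r/2$, so $S\subset\widetilde Y\setminus O$. By Lemma \ref{sides}, $S$ is the disjoint union of the relatively open sets $S\cap Y_+$ and $S\cap Y_-$, which are exchanged by $\iota$. This is impossible, since $S$ is connected.
\end{proof}

From now on we drop the tildes. Note that $W$, $E$ and $X$ are simply connected, hence orientable. For a class $u\in H^k(W;\Lambda)$, write
$$\bar u=z^*u-m^*u\in H^k(X;\Lambda).$$
These are the pull-backs of the zero-divisors used by Farber \cite{Fa03} in the study of topological complexity. Since $z$ and $m$ are $\iota$-invariant, the same formula defines a class on $X'$, which we also call $\bar u$.

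By the Gauss equation, the sectional curvature of $W$ is at most $\kappa^2$. By Lemma \ref{bow} (1), closed geodesics have length at least $2r$. So Klingenberg's lemma shows that the injectivity radius of $W$ is at least $r$. Therefore the open set
\begin{equation}\label{D}
D=\{(\xi,z)\in X~|~\dist(z,x_+(\xi))<r\}\supset O
\end{equation}
deformation retracts onto the graph of $x_+:E\to W$. On $D$ the map $z$ is homotopic to $x_+$, which is homotopic to $m$ along $\gamma_\xi$. Thus every class $\bar u$ vanishes on $D$, and in particular on $O$. The involution improves this as follows.

\begin{lem}\label{vanishing}
Let $1\leq k\leq n-2$. Then $\iota^*$ is the identity on $H^k(Y;\Lambda)$, and for each $u\in H^k(W;\Lambda)$ the class $\bar u$ vanishes on $Y_+$ and on $Y_-$.
\end{lem}

\begin{proof}
The map $(m,z):X\to W\times W$ is an oriented $S^{n-1}$-bundle, so it is surjective on $H^k$ by the Gysin sequence. In view of Proposition \ref{codim}, every class in $H^k(Y;\Lambda)$ is pulled back from $W\times W$, and is therefore fixed by $\iota^*$.

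Since $\bar u$ vanishes on $Y_+\cap Y_-=O$, the Mayer--Vietoris sequence provides a class $e\in H^k(Y;\Lambda)$ with $e|_{Y_+}=\bar u|_{Y_+}$ and $e|_{Y_-}=0$. Then
$$\bar u|_{Y_+}=(\iota^*e)|_{Y_+}=\iota^*(e|_{Y_-})=0.$$
Applying $\iota^*$ gives $\bar u|_{Y_-}=0$ as well.
\end{proof}

\section{Cohomology and the sphere theorem}

In this section we compute the homology of $W$ and complete the proof of Theorem \ref{main}. Odd primes are treated first.

\begin{prop}\label{odd}
$H_*(W;\Z)$ has no torsion of odd order.
\end{prop}

\begin{proof}
Suppose that there is $p$-torsion for an odd prime $p$, and let $d$ be the least degree in which it occurs. By Proposition \ref{embedded}, $d\geq2$. The torsion subgroups of $H_d(W;\Z)$ and $H_{n-d-1}(W;\Z)$ are isomorphic, so $2d+1\leq n$. In particular $d+1\leq n-2$. Hence Lemma \ref{vanishing} applies in degrees $d$ and $d+1$, and $m^*:H^*(W)\to H^*(E)$ is injective in these degrees. Recall that the product of a class vanishing on $Y_+$ with a class vanishing on $Y_-$ vanishes on $Y$.

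Assume first that $d$ is even, and take $0\neq u\in H^d(W;\Z_p)$. Then $\bar u^2$ vanishes on $Y$, and hence on $X$ because $2d\leq n-1$. But its K\"unneth component in $H^d(E;\Z_p)\otimes H^d(W;\Z_p)$ is $-2\,m^*u\otimes u\neq0$, a contradiction.

Assume next that $d$ is odd. The group $H^{d+1}(W;\Z)$ has a nontrivial cyclic direct summand whose order $q$ is a power of $p$. Let $v$ generate it. The reduction $v_p$ of $v$ modulo $p$ is nonzero. Let $\beta$ be the Bockstein homomorphism of $0\to\Z\to\Z\to\Z_q\to0$. Since $qv=0$, we have $v=\beta u$ for some $u\in H^d(W;\Z_q)$. The class $\bar u\,\bar v\in H^{2d+1}(X;\Z_q)$ vanishes on $Y$, so it comes from $H^{2d+1}(X,Y;\Z_q)$. This group is zero if $2d+1<n$. If $2d+1=n$, all its elements are reductions of integral classes, by \eqref{duality}. In both cases
$$0=\beta(\bar u\,\bar v)=\beta(\bar u)\,\bar v=\bar v^2\in H^{2d+2}(X;\Z).$$
Reduce modulo $p$. Since $d+1$ is even, the K\"unneth component of bidegree $(d+1,d+1)$ is $-2\,m^*v_p\otimes v_p\neq0$, again a contradiction.
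\end{proof}

At the prime $2$, the cup square has to be replaced by its equivariant refinement. Until the end of the proof of Proposition \ref{middle}, all coefficients are in $\Z_2$. We recall the classical facts that we need.

\medskip
\noindent\textbf{Theorem (Steenrod \cite{SE62}, Nishida \cite{Ni68}; see also \cite{Mi74}).}
{\itshape For a pair $(A,A_0)$, let $\Z_2$ act on $(A,A_0)^2=(A\times A,\ A_0\times A\cup A\times A_0)$ by exchanging the factors. Let $\tau$ be the generator of $H^1(B\Z_2)$, and let $\tr$ be the transfer from ordinary to Borel equivariant cohomology. There is a natural operation $P:H^d(A,A_0)\to H^{2d}_{\Z_2}((A,A_0)^2)$, with $P0=0$, such that $Pa$ restricts to $a\times a$ in ordinary cohomology. When $A_0=\emptyset$, its restriction to the diagonal is $\sum_i\tau^{d-i}\Sq^ia$. Moreover,
\begin{equation}\label{nishida}
\Sq^kPa=\sum_{2j\leq k}\binom{d-j}{k-2j}\tau^{k-2j}P(\Sq^ja)+\sum_{2i<k}\tr(\Sq^ia\times \Sq^{k-i}a).
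\end{equation}}

We apply this to the pair $(X,Y_+)$. By Lemma \ref{sides}, $(\mathrm{id},\iota)$ is an equivariant map of pairs $(X,Y)\to(X,Y_+)^2$. Since $\iota$ is free, the equivariant cohomology of $(X,Y)$ is $H^*(X',Y')$, and $\tau$ becomes the class of the double cover $\varpi:X\to X'$. This class is pulled back from $E'$, where it is the first Stiefel--Whitney class of the tautological line bundle. For $a\in H^d(X,Y_+)$, put
$$Q(a)=(\mathrm{id},\iota)^*Pa\in H^{2d}(X',Y').$$
Then
\begin{equation}\label{Q1}
\varpi^*Q(a)=a\cup\iota^*a.
\end{equation}
Call $a$ a \emph{lift} of $\bar u$ if its image in $H^d(X)$ is $\bar u$. Now $\bar u$ is pulled back from $X'$, and $(\varpi\times\varpi)\circ(\mathrm{id},\iota)$ is the composition of $\varpi$ with the diagonal map of $X'$. By naturality, for any lift $a$ of $\bar u$, the image of $Q(a)$ in $H^{2d}(X')$ is $\sum_i\tau^{d-i}\Sq^i\bar u$. Let $\R P^{n-1}$ be a fiber of $E'\to W$. As $m$ is constant on $\R P^{n-1}\times W\subset X'$, we obtain for $d\geq1$
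\begin{equation}\label{Q2}
Q(a)|_{\R P^{n-1}\times W}=\sum_{i=0}^d\tau^{d-i}\otimes \Sq^iu.
\end{equation}

\begin{prop}\label{two}
$H^d(W;\Z_2)=0$ whenever $0<d<n$ and $2d\neq n$.
\end{prop}

\begin{proof}
By Poincar\'e duality we may assume $2d\leq n-1$, and then $d\leq n-2$. Let $u\in H^d(W)$. By Lemma \ref{vanishing}, $\bar u$ has a lift $a$. The class $Q(a)$ lies in $H^{2d}(X',Y')$, which is zero by Proposition \ref{codim}. The term $i=0$ of \eqref{Q2} gives $\tau^d\otimes u=0$, and so $u=0$.
\end{proof}

In the middle degree, the lift must be chosen with some care.

\begin{lem}\label{lift}
Let $n=2d$ and $u\in H^d(W;\Z_2)$. Then $\bar u$ has a lift $a\in H^d(X,Y_+)$ such that $\Sq^dQ(a)=\tau^dQ(a)$.
\end{lem}

\begin{proof}
Note that $2\leq d\leq n-2$. Call a class of degree $d$ \emph{special} if it is annihilated by $\Sq^i$ for $0<i<d$. By Proposition \ref{two}, $u$ is special, and so is $\bar u$. We first construct a special lift.

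The set $D$ in \eqref{D} deformation retracts onto a retract of $X$. Hence $H^*(X)\to H^*(D)$ is surjective and $H^*(X,D)\to H^*(X)$ is injective. Thus $\bar u$ comes from a special class in $H^d(X,D)$. Let $a'\in H^d(Y,O)$ be its restriction. The relative Mayer--Vietoris sequence gives an isomorphism
$$H^*(Y,Y_+)\oplus H^*(Y,Y_-)\cong H^*(Y,O)$$
commuting with Steenrod squares. So $a'=a_++a_-$ with special classes $a_\pm\in H^d(Y,Y_\pm)$. Put
$$a''=a_++\iota^*a_-\in H^d(Y,Y_+).$$
This class is special. Its image in $H^d(Y)$ is $\bar u|_Y$, because $\iota^*$ is the identity on $H^d(Y)$ by Lemma \ref{vanishing}. By Proposition \ref{codim} and the exact sequence of the triple $(X,Y,Y_+)$, the restriction $H^k(X,Y_+)\to H^k(Y,Y_+)$ is bijective for $k=d$ and injective for $k\leq n-1$. Hence $a''$ extends to a special class $a\in H^d(X,Y_+)$. It is a lift of $\bar u$, since $H^d(X)\to H^d(Y)$ is injective.

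For a special class, \eqref{nishida} with $k=d$ reduces to
$$\Sq^dQ(a)=\tau^dQ(a)+\tr\big(a\cup\iota^*(a^2)\big).$$
Here $a^2=a\cup\bar u$, so $a\cup\iota^*(a^2)=\varpi^*(Q(a)\cup\bar u)$ by \eqref{Q1}. Since $\tr\circ\varpi^*$ is multiplication by $2$, the transfer term vanishes.
\end{proof}

\begin{prop}\label{middle}
If $n=2d$, then $\dim H^d(W;\Z_2)\leq1$.
\end{prop}

\begin{proof}
Suppose $0\neq u\in H^d(W)$, and let $w=w_d(W)$ be the middle Stiefel--Whitney class. We claim that there is a continuous map
\begin{equation}\label{mu}
\mu:E'\to W\qquad\text{with}\quad\mu^*w=\tau^d.
\end{equation}

Take $a$ as in Lemma \ref{lift}. By Proposition \ref{codim} and excision,
$$H^*(X',Y')\cong\bigoplus_G H^*(X',X'\setminus G),$$
where $G$ runs over the components of $\Gamma'$. The splitting respects Steenrod squares and multiplication by $\tau$. As noted after \eqref{duality}, components with boundary contribute nothing in degree $n$. For a component $G$ without boundary, the summand is the free $H^*(G)$-module on the Thom class $U_G$ of the normal bundle $z^*TW|_G$. Hence
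$$Q(a)=\sum_{G\in\mathcal{G}}U_G$$
for some set $\mathcal{G}$ of components without boundary. Thom's formula reads $\Sq^dU_G=z^*w\cdot U_G$. Comparing it with Lemma \ref{lift}, we find
\begin{equation}\label{onG}
z^*w|_G=\tau^d|_G\qquad\text{for all }G\in\mathcal{G}.
\end{equation}
Since $d+1\leq n-1$, formula \eqref{Q2} shows that $\tau Q(a)\neq0$. Thus $\tau|_G\neq0$ for some $G\in\mathcal{G}$, and this $G$ is not simply connected. The projection $G\to E'$ is a local diffeomorphism of closed connected manifolds, hence a covering. As $\pi_1(E')=\Z_2$, it is a diffeomorphism. So $G$ is the graph of a map $\mu:E'\to W$, and \eqref{onG} proves the claim.

By the projective bundle formula, $H^*(E')$ is a free module over its subring $H^*(W)$ with basis $1,\tau,\dots,\tau^{n-1}$. In view of Proposition \ref{two}, the defining relation is $\tau^n=w\tau^d+w_n(W)$. From \eqref{mu} we see that $w\neq0$, and therefore
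$$\mu^*(w^2)=w\tau^d+w_n(W)\notin H^n(W).$$
So $w^2$ is the nonzero element of $H^n(W)$, and $0$ is the only element of $H^n(W)$ which $\mu^*$ maps into $H^n(W)$.

For $v\in H^d(W)$, let $\lambda(v)\in\Z_2$ be the coefficient of $\tau^d$ in $\mu^*v\in H^d(E')=H^d(W)\oplus\Z_2\tau^d$. Then $\lambda$ is linear and $\lambda(w)=1$, so $H^d(W)=\Z_2w\oplus\ker\lambda$. If $v,v'\in\ker\lambda$, then $\mu^*(vv')\in H^n(W)$, whence $vv'=0$. On the other hand, $w$ is the $d$-th Wu class, because $W$ has no cohomology in degrees strictly between $0$ and $d$. Thus $wv=v^2=0$ for $v\in\ker\lambda$. We have shown that $\ker\lambda$ is orthogonal to all of $H^d(W)$. By Poincar\'e duality, $\ker\lambda=0$.
\end{proof}

\begin{rem}
For $W=\mathbb{C}P^2$, a map as in \eqref{mu} is obtained by sending a tangent direction to the pole of the complex projective line which it spans.
\end{rem}

It remains to distinguish $\mathbb{H}P^2$ and $\mathbb{O}P^2$ from the other manifolds with the same homology. The next lemma is known (see \cite{Pe24a}, and \cite{CL26} for a stronger statement). We include a short proof along the lines of \cite{Pe24a} in the dimensions that we need.

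\begin{lem}\label{psc}
If $n\geq7$, then $W$ admits a metric of positive scalar curvature.
\end{lem}

\begin{proof}
Let $H$ be the trace of $h$. The mean value of $|h(v,v)|^2$ over the unit sphere of a tangent space is $(|H|^2+2|h|^2)/(n(n+2))$, and it is less than $3/2$. So the scalar curvature satisfies
$$\mathrm{Sc}=|H|^2-|h|^2\geq|H|^2-\tfrac34n(n+2).$$
Split $f=f^\top+f^\perp$ into tangential and normal parts. From $|H+nf^\perp|^2\geq0$, $|f^\perp|^2\leq1-|f^\top|^2$ and $\mathrm{div}f^\top=n+\langle H,f\rangle$, we get
$$|H|^2\geq n^2-2n\,\mathrm{div}f^\top+n^2|f^\top|^2.$$
For any smooth function $\psi$, integration by parts then yields
$$\int_W\big(4|\nabla\psi|^2+\mathrm{Sc}\,\psi^2\big)\geq\int_W|2\nabla\psi+n\psi f^\top|^2+\frac{n(n-6)}4\int_W\psi^2.$$
Hence the conformal Laplacian $-\frac{4(n-1)}{n-2}\triangle+\mathrm{Sc}$ is positive, and its first eigenfunction provides a conformal metric of positive scalar curvature.
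\end{proof}

The last ingredient is the classification of manifolds which are like projective planes.

\medskip
\noindent\textbf{Theorem (Adams \cite{Ad60}, Eells--Kuiper \cite{EK62}, Freedman \cite{Fr82}, Kramer--Stolz \cite{KS07}).}
{\itshape Let $M$ be a closed simply connected smooth manifold with $H_*(M;\Z)\cong\Z^3$. Then $\dim M\in\{4,8,16\}$. If $\dim M=4$, then $M$ is homeomorphic to $\mathbb{C}P^2$. If $\dim M=8$ or $16$, the diffeomorphism type of $M$ is determined by the Pontryagin number $p_1^2[M]$ or $p_2^2[M]$, respectively, and there is an integer $t$ such that
\begin{align*}
p_1^2[M]&=4(2t+1)^2, & \widehat A(M)&=-\tfrac{1}{56}\,t(t+1) &&(\dim M=8),\\
p_2^2[M]&=36(2t+1)^2, & \widehat A(M)&=-\tfrac{1}{16256}\,t(t+1) &&(\dim M=16).
\end{align*}}

This formulation is contained in the introduction, Corollary B and Section 1 of \cite{KS07}. We can now give the

\medskip
\noindent\textbf{Proof of Theorem \ref{main}:}
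\begin{proof}
By Proposition \ref{embedded}, $f$ is an embedding and $W$ is simply connected. Any $2$-torsion in $H_*(W;\Z)$ would produce nonzero $\Z_2$-cohomology in two consecutive degrees strictly between $0$ and $n$, which Proposition \ref{two} excludes. Together with Proposition \ref{odd}, this shows that $H_*(W;\Z)$ is free. By Propositions \ref{two} and \ref{middle}, its total rank is $2$ or $3$.

If the rank is $2$, then $W$ is a homotopy sphere. It is homeomorphic to $S^n$ by the solution of the Poincar\'e conjecture, due to Smale, Freedman and Perelman.

If the rank is $3$, the theorem quoted above applies, and it settles the case $n=4$. For $n=8$ or $16$, the manifold $W$ is spin because $H^2(W;\Z_2)=0$. By Lemma \ref{psc} and the theorem of Lichnerowicz \cite{Li63}, $\widehat A(W)=0$. Hence $(2t+1)^2=1$. The same holds for $\mathbb{H}P^2$ and $\mathbb{O}P^2$, which are spin and have positive scalar curvature. Therefore $W$ is diffeomorphic to one of them.
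\end{proof}

\begin{rem}
The assumption $n\geq3$ was used in Lemma \ref{sides} to make $\widetilde Y$ simply connected. It cannot be dropped: the Veronese surface and its double cover have $\kappa(f)^2=4/3$, and they violate the two conclusions of Proposition \ref{embedded}.
\end{rem}

\section{The optimal constant in Leung's conjectures}

We close with three examples which show that the constants are optimal. The first is classical. The other two are lifts to the sphere of parallel submanifolds of complex projective spaces found by Naitoh \cite{Na81}, and the formula in the third is taken from \cite{CL26}. We include the computations for the reader's convenience.

\begin{examp}\label{veronese}
The Veronese embedding
$$f([x])=\sqrt{\tfrac{n+1}{n}}\Big(xx^T-\tfrac1{n+1}I\Big),\qquad x\in S^n(1),$$
maps $\R P^n$ into the unit sphere of the space of traceless real symmetric matrices. The induced metric is round and the components of $f$ are spherical harmonics of degree two, so the embedding is minimal by Takahashi's theorem. Geodesics are mapped to circles of radius $\sqrt{(n+1)/(2n)}$. By \eqref{kappasigma}, $\sigma(\R P^n)=\frac{n-1}{n+1}$. In particular, $\sigma(\R P^3)=1/2$.
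\end{examp}

\begin{examp}\label{wu}
Equip the space of complex symmetric $3\times3$ matrices with the inner product $\frac13\mathrm{Re}\,\Tr(A_1A_2^*)$. The group $\mathrm{SU}(3)$ acts on it isometrically by $A\mapsto gAg^T$, and the orbit of $I$ is
$$W^5=\mathrm{SU}(3)/\mathrm{SO}(3)\subset S^{11}(1).$$
By the exact homotopy sequence, $W^5$ is simply connected and $\pi_2(W^5)=\Z_2$.

The tangent space at $I$ consists of the matrices $\mi S$ with $S$ real, symmetric and traceless. The curve $\exp(\mi tS)$ lies in $W^5$, and its acceleration $-S^2$ at $t=0$ is normal to $W^5$. Hence $h(\mi S,\mi S)=-S^2$. If $|\mi S|=1$, then $\Tr S^2=3$. Since $\Tr S^4=\frac12(\Tr S^2)^2$ for traceless $3\times 3$ matrices, we get $|h(\mi S,\mi S)|^2=3/2$. The trace of $h$ at $I$ is a real symmetric matrix invariant under $\mathrm{SO}(3)$, so it is a multiple of the position vector $I$. By homogeneity, $W^5$ is minimal in $S^{11}(1)$ and $\sigma(W^5)=1/2$.
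\end{examp}

\begin{examp}\label{product}
Define $f:S^{n-1}\times S^1\to S^{2n+1}(1)\subset\mathbb{C}^n\times\mathbb{C}$ by
$$f(x,t)=\Big(\sqrt{\tfrac23}\,e^{\mi t}x,\ \sqrt{\tfrac13}\,e^{2\mi t}\Big).$$
The induced metric is $\frac23(|dx|^2+3\,dt^2)$. Along a unit speed geodesic, $\alpha=|x'|$ and $\delta=t'$ are constants with $\alpha^2+3\delta^2=3/2$. The squared length of the acceleration is
$$\tfrac23\big((\alpha^2+\delta^2)^2+4\alpha^2\delta^2\big)+\tfrac{16}3\delta^4=\tfrac23(\alpha^2+3\delta^2)^2=\tfrac32.$$
Thus $\sigma(S^{n-1}\times S^1)=1/2$, and the constant in Theorem \ref{main} is optimal for every $n\geq3$.
\end{examp}

\noindent\textbf{Proof of Theorem \ref{leung} and Corollary \ref{gromov}:}
\begin{proof}
By \eqref{kappasigma}, the condition $\sigma(W)<1/2$ means $\kappa(f)<\sqrt{3/2}$. So part (1) of Theorem \ref{leung} follows from Theorem \ref{main}. Part (2) is given by Examples \ref{veronese}--\ref{product}. The lower bound in Corollary \ref{gromov} is immediate from Theorem \ref{main}, and Example \ref{wu} attains it for $\mathrm{SU}(3)/\mathrm{SO}(3)$.
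\end{proof}

\end{document}
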